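\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Loop percolation on nonamenable graphs]{Critical curve of loop percolation on nonamenable transitive graphs}
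\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study percolation of the random walk loop ensemble with intensity $\alpha$ and killing $\kappa>-1$ on an arbitrary nonamenable transitive graph. We prove that the critical intensity $\alpha_c(\kappa)$ is comparable, uniformly in $\kappa$, to the reciprocal of $\sum_n n\,p_n(1+\kappa)^{-n}$, where $p_n$ is the return probability of the walk. This decides on every transitive graph when $\alpha_c(\kappa)$ is positive, a question answered for regular trees by Makowiec and Sapozhnikov. At the critical killing $\kappa_c=\rho-1$, where $\rho$ is the spectral radius, the curve may jump or vanish logarithmically, but it never vanishes faster than $\sqrt{\kappa-\kappa_c}$. The last fact comes with the bound $p_n\le C\rho^nn^{-3/2}$ on all nonamenable transitive graphs, which settles a folklore conjecture. We also prove sharpness of the phase transition for all $\kappa\neq\kappa_c$ on unimodular graphs, and estimate the percolation probability at $\kappa_c$ from both sides.
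\end{abstract}

\maketitle

\section{Introduction}

Let $\bG=(V,E)$ be an infinite connected transitive simple graph of finite degree $d$, with a distinguished vertex $0$. A \emph{based loop} of length $n\ge2$ is a sequence $(v_1,\dots,v_n)$ in which consecutive vertices, as well as $v_n$ and $v_1$, are adjacent. A \emph{loop} is a based loop considered up to cyclic rotation. Given $\kappa>-1$, assign the weight
\[
\frac1n\Big(\frac{1}{(1+\kappa)d}\Big)^n
\]
to every based loop of length $n$, and let $\mu_\kappa$ be the induced measure on loops. The Poisson point process with intensity $\alpha\mu_\kappa$ is denoted by $\cL_{\alpha,\kappa}$, and its loops are called \emph{open}.

The cluster $\cC(x)$ consists of $x$ and all vertices that can be reached from $x$ along a chain of successively intersecting open loops. We put
\[
\theta(\alpha,\kappa)=\P_{\alpha,\kappa}\big(|\cC(0)|=\infty\big),\qquad \chi(\alpha,\kappa)=\E_{\alpha,\kappa}\big[|\cC(0)|\big],
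\]
and consider the two thresholds
\[
\alpha_c(\kappa)=\inf\{\alpha\ge0:\theta(\alpha,\kappa)>0\},\qquad
\alpha_\#(\kappa)=\sup\{\alpha\ge0:\chi(\alpha,\kappa)<\infty\}.
\]
Both are non-decreasing in $\kappa$, and $\alpha_\#\le\alpha_c$.

Let $p_n$ be the probability that simple random walk on $\bG$ is back at its starting point after $n$ steps, and set
\[
\rho=\lim_{n\to\infty}p_{2n}^{1/2n},\qquad \kappa_c=\rho-1 .
\]
Recall that $\bG$ is nonamenable if and only if $\rho<1$. For the regular tree $\T_d$, Makowiec and Sapozhnikov \cite[Theorem~1.1]{MS26} proved that $\alpha_c(\kappa)>0$ exactly when $\kappa>\kappa_c$, and they found an equation for $\alpha_c(\kappa)$. Their analysis rests on a renewal structure that is particular to trees. In this paper, we determine the critical curve up to a constant factor using only nonamenability.

\subsection{Results}
The answer is expressed through the series
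\begin{equation}\label{def:gM}
g(\kappa)=\sum_{n\ge0}\frac{p_n}{(1+\kappa)^{n}},\qquad M(\kappa)=\sum_{n\ge1}\frac{n\,p_n}{(1+\kappa)^{n}}.
\end{equation}
They converge for $\kappa>\kappa_c$ and diverge for $\kappa<\kappa_c$. We use the convention $1/\infty=0$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and $\rho$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\bG$ be nonamenable. For every $\kappa>-1$,
\begin{equation}\label{eq:main}
\frac1{M(\kappa)}\ \le\ \alpha_\#(\kappa)\ \le\ \alpha_c(\kappa)\ \le\ \frac{C}{M(\kappa)}.
\end{equation}
In particular, $\alpha_c(\kappa_c)=0$ if and only if $\sum_n n\,p_n\rho^{-n}=\infty$.
\end{theorem}

The first inequality is the usual comparison with a branching process. The content of the theorem is the last inequality. It fails on $\Z^3$ and $\Z^4$, where $M(0)=\infty$ but $\alpha_c(0)>0$, see \cite{CS16}. Together with known results in the amenable case, Theorem~\ref{thm:main} gives a complete classification.

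\begin{corollary}\label{cor:all}
On any infinite transitive graph, $\alpha_c(\kappa)>0$ if and only if either $M(\kappa)<\infty$, or $\kappa=0$ and the graph is transient.
\end{corollary}

On $\T_d$, the curve has order $\sqrt{\kappa-\kappa_c}$ near $\kappa_c$ \cite[Theorem~1.3]{MS26}. We show that the tree is extremal.

\begin{theorem}\label{thm:sqrt}
Let $\bG$ be nonamenable. Then
\begin{equation}\label{eq:sqrt}
\alpha_c(\kappa)\ge\frac1{M(\kappa)}\ge c\sqrt{\kappa-\kappa_c}\quad\text{for all }\kappa\ge\kappa_c,
\end{equation}
and
\begin{equation}\label{eq:return}
p_n\le C\rho^n n^{-3/2}\quad\text{for all }n\ge1.
\end{equation}
\end{theorem}

\begin{remark}
It is a folklore conjecture, recorded by Tang \cite{Tan22}, that $p_n=O(\rho^nn^{-3/2})$ on every transient transitive graph. The amenable case follows from Varopoulos' estimates, see \cite{Woe00}. Tang proved it for graphs with a closed, transitive, amenable and nonunimodular group of automorphisms. The bound \eqref{eq:return} covers all remaining cases. The exponent $3/2$ is attained on $\T_d$.
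\end{remark}

Next, we identify the two thresholds in \eqref{eq:main} with each other.

\begin{theorem}\label{thm:sharp}
Let $\bG$ be nonamenable.
\begin{enumerate}
\item[(i)] If $\kappa'<\kappa$, then $\alpha_c(\kappa')\le\alpha_\#(\kappa)$. Hence $\alpha_c(\kappa)=\alpha_\#(\kappa)$ for all but countably many $\kappa$.
\item[(ii)] If $\bG$ is unimodular, for instance a Cayley graph, then $\alpha_c(\kappa)=\alpha_\#(\kappa)$ for every $\kappa\ne\kappa_c$. The equality also holds at $\kappa_c$ if $M(\kappa_c)=\infty$.
\end{enumerate}
\end{theorem}

Since $M(\kappa_c)=\infty$ on $\T_d$, this contains the sharpness theorem \cite[Theorem~1.7]{MS26}, through which the equation for $\alpha_c$ is derived there.

Finally, suppose that $M(\kappa_c)=\infty$, so that $\alpha_c(\kappa_c)=0$. For $\alpha>0$, define $\eps_\alpha>0$ and $\Theta(\alpha)$ by
\[
\alpha M(\kappa_c+\eps_\alpha)=1,\qquad \Theta(\alpha)=\alpha\big(g(\kappa_c)-g(\kappa_c+\eps_\alpha)\big).
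\]
Both are increasing in $\alpha$. On a nonamenable graph $g(\kappa_c)$ is finite, see \eqref{eq:gbound}.

\begin{theorem}\label{thm:theta}
Let $\bG$ be nonamenable with $M(\kappa_c)=\infty$. For all $\alpha\in(0,1]$,
\[
c\,\Theta(c\alpha)\le\theta(\alpha,\kappa_c)\le\Theta(2\alpha)\le C\alpha^2 .
\]
\end{theorem}

If $p_{2n}\asymp\rho^{2n}n^{-a}$, then summing the series \eqref{def:gM} in Theorems~\ref{thm:main} and~\ref{thm:theta} gives Table~\ref{tab}. One has $a=3/2$ on every Cayley graph of a non-elementary hyperbolic group \cite{Gou14}, so the orders $\sqrt{\kappa-\kappa_c}$ and $\alpha^2$ found in \cite{MS26} hold on all of these graphs. On $\T_k\times\Z^m$ with $k\ge3$, one has $a=(3+m)/2$ \cite{CaS87}. Thus the transition at $\kappa_c$ has infinite order on $\T_k\times\Z$. On $\T_k\times\Z^2$ the critical curve jumps at $\kappa_c$, so the criterion $\kappa>\kappa_c$ of \cite{MS26} is not valid on all nonamenable graphs.

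\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
 & $\alpha_c(\kappa_c+\eps)$ as $\eps\downarrow0$ & $\theta=\theta(\alpha,\kappa_c)$ as $\alpha\downarrow0$\\
\midrule
$3/2\le a<2$ & $\asymp\eps^{2-a}$ & $\theta\asymp\alpha^{1/(2-a)}$\\
$a=2$ & $\asymp1/\log(1/\eps)$ & $\log\theta\asymp-1/\alpha$\\
$a>2$ & $\asymp1$ & $\theta=0$ for small $\alpha$
\end{tabular}
\medskip
\caption{Behavior near $\kappa_c$ when $p_{2n}\asymp\rho^{2n}n^{-a}$.}\label{tab}
\end{table}

\begin{remark}
We do not obtain a closed equation for $\alpha_c$ beyond trees, and we do not treat $\theta$ on the positive part of the curve. If $M(\kappa_c)<\infty$, we show that $\alpha_c(\kappa_c)$ and $\alpha_\#(\kappa_c)$ are comparable, but not that they are equal.
\end{remark}

\subsection{Proof ideas}
The loops through one vertex have total volume of order $\alpha M(\kappa)$. To produce an infinite cluster when this quantity is large, we show that the loops meeting an \emph{arbitrary} finite set $S$ have total volume at least $c\alpha M(\kappa)|S|$, with $c$ uniform as $\kappa\downarrow\kappa_c$. The spectral gap does not give this directly, because the weighted walk has spectral radius $\rho/(1+\kappa)$, which tends to $1$.

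We use Hardy inequalities instead. Any two positive superharmonic functions give a Hardy weight, which is large where their logarithmic gradients differ. We fix one function and take the other to be the Green function $G(y,\cdot)$ with a variable pole $y$. The key observation, Lemma~\ref{l:average}, is that if $y$ is sampled proportionally to $G(x,y)^2$, then the logarithmic gradient of $G(y,\cdot)$ at $x$ has variance at least of order $1-\rho$. On average it therefore differs from the gradient of any fixed function.

Testing the Hardy inequalities on the potential of a set $S$ gives the volume bound. Testing them on the minimum of two Green functions shows that the triangle diagram dominates the cube of the bubble diagram. This is a differential inequality in $\kappa$, and Theorem~\ref{thm:sqrt} follows by integration.

\subsection{Literature review}
Loop clusters on general graphs were introduced by Le Jan and Lemaire \cite{LJL13}, who compared them with Bernoulli percolation. Chang and Sapozhnikov \cite{CS16} treated $\Z^d$, and the lower bound in \eqref{eq:main} is their branching argument. For $\kappa=0$, the metric graph model has threshold $1/2$ on transient transitive graphs, by Lupu \cite{Lup16} and Chang, Du and Li \cite{CDL24}. After \cite{MS26}, Betz, Drewitz, Klippel and M\"onch \cite{BDKM26} proved $\alpha_c=\alpha_\#$ on $\T_d$ for general Poisson ensembles of connected sets with a finite second moment. M\"onch \cite{Mon26} determined the threshold of the metric graph model without killing on a large class of weighted trees.

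The work closest to Theorem~\ref{thm:main} is that of Pete and Rokob \cite{PR25}. They ask whether a Poisson ensemble of connected sets with infinite second moment on a nonamenable Cayley graph percolates at every intensity. They prove this on free products, and on all nonamenable unimodular graphs when the sets are traces of unconditioned random walks. Theorem~\ref{thm:main} answers their question for loops. Our exploration in Section~\ref{sec:explore} follows their scheme, with Proposition~\ref{p:capacity} in the role played there by the linear lower bound on random walk capacity.

Lemma~\ref{l:hardy} is the known supersolution construction of Hardy weights \cite{DFP14,KPP18}. The proof of Theorem~\ref{thm:sharp} adapts arguments of Duminil-Copin and Tassion \cite{DCT16} and of Hutchcroft \cite{Hut20}, and uses a lemma of Schramm, see \cite{Koz11}.

\subsection{Outline of the paper}
Section~\ref{sec:notation} fixes notation and collects elementary bounds. Section~\ref{sec:hardy} contains the Hardy inequalities and their two applications. In Section~\ref{sec:explore}, we construct infinite clusters. Theorems~\ref{thm:main} and~\ref{thm:sqrt} and Corollary~\ref{cor:all} are proven in Section~\ref{sec:proofs}, Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}, and Theorem~\ref{thm:theta} in Section~\ref{sec:theta}.

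\section{Notation and preliminary results}\label{sec:notation}

In this section $\bG$ may be amenable.

\subsection{Notation}
We abbreviate $z=1+\kappa$ and $u_n=p_nz^{-n}$, and drop $\kappa$ from the notation when it is fixed. Note that $u_0=1$ and $u_1=0$. The transition operator $P$ of simple random walk is self-adjoint on $\ell^2(V)$ and has norm $\rho$. We put $Q=P/z$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2(V)$.

For a loop $\ell$, let $\len(\ell)$ be its length, $|\ell|$ the number of distinct vertices it visits, and $N_x(\ell)$ the number of its visits to $x$. In set notation, $\ell$ stands for its vertex set.

\subsection{Green's function}
Let $\kappa>\kappa_c$. The operator $G=(I-Q)^{-1}=\sum_nQ^n$ is bounded and symmetric, has positive entries, and has norm at most $z/(\kappa-\kappa_c)$. We write $G_y=G(y,\cdot)\in\ell^2(V)$. By transitivity, for every $y$,
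\begin{equation}\label{def:BT}
\begin{gathered}
G(y,y)=g,\qquad B:=\|G_y\|^2=\sum_{n\ge0}(n+1)u_n=g+M,\\
T:=\langle G_y,GG_y\rangle=\sum_{n\ge0}\binom{n+2}{2}u_n .
\end{gathered}
\end{equation}
These last two quantities are the bubble and triangle diagrams.

The weight of a path with $n$ steps is $(zd)^{-n}$. For a finite set $S$, let $G^S(x,y)$ be the total weight of the paths from $x$ to $y$ that avoid $S$. For $x\in S$, let $H_S(y,x)$ be the total weight of the paths from $y$ to $x$ that visit $S$ only at their last vertex. Splitting a path at its first visit to $S$ gives
\begin{equation}\label{eq:entrance}
G(y,v)-G^S(y,v)=\sum_{x\in S}H_S(y,x)G(x,v).
\end{equation}
For $S=\{x\}$, the choice $v=x$ shows that $H_{\{x\}}(y,x)=G(y,x)/g$. Therefore
\begin{equation}\label{eq:supermult}
G(y,x)G(x,v)\le g\,G(y,v)\qquad\text{for all }x,y,v.
\end{equation}

\subsection{Loop percolation tools}
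Let $\nu$ be the measure on based loops with $v_1=0$ that gives mass $(zd)^{-n}$ to each such loop of length $n$. Its image on loops is $N_0\,d\mu_\kappa$, and $\nu(\len=n)=u_n$ for $n\ge1$. Hence, for every $\kappa>-1$ and every $x$,
\begin{equation}\label{eq:length}
\mu_\kappa\big(\ell:x\in\ell,\ \len(\ell)=n\big)\le u_n .
\end{equation}
For $\kappa>\kappa_c$, a finite set $S$ and $y\notin S$, we have the standard identity (see \cite{LJ11})
\begin{equation}\label{eq:logG}
\mu_\kappa(\ell:y\in\ell,\ \ell\cap S=\emptyset)=\log G^S(y,y).
\end{equation}
Indeed, if $F$ is the weight of first returns to $y$ that avoid $S$, then the loops in question with $N_y=k$ have mass $F^k/k$, and $G^S(y,y)=1/(1-F)$.

\begin{lemma}\label{l:easy}
\begin{enumerate}
\item[(a)] If $\alpha M(\kappa)<1$, then $\chi(\alpha,\kappa)\le(1-\alpha M(\kappa))^{-1}$.
\item[(b)] If $\kappa<\kappa_c$, then $\alpha_c(\kappa)=0$.
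\item[(c)] If $\rho<1$, then $\alpha_c(\kappa)\le z^2d/(1-\rho)$ for all $\kappa>-1$, and $M(\kappa)\le z^{-2}(1-\rho)^{-2}$ for all $\kappa\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $J(x,y)=\mu_\kappa(\ell:x,y\in\ell)$. By \eqref{eq:length}, the row sums of $J$ are at most $M$. A shortest chain of open loops from $0$ to $y$ consists of distinct loops, so $\P(y\in\cC(0))\le\sum_{k\ge0}\alpha^kJ^k(0,y)$. Now sum over $y$.

(b) Let $y$ be at distance $k\ge1$ from $0$. Consider the based loops that run from $0$ to $y$ and back along a fixed geodesic and then follow any closed path. They show that $J(0,y)\ge(zd)^{-2k}\sum_nu_n/(n+2k)$. This is infinite because $z<\rho$. So $\cC(0)=V$ almost surely for every $\alpha>0$.

(c) As in \cite{LJL13}, the loops of length two form a Bernoulli bond percolation with parameter $1-\exp(-\alpha/(zd)^2)$. For finite $S$ with edge boundary $\partial S$, we have $|S|-|\partial S|/d=\langle\mathbf 1_S,P\mathbf 1_S\rangle\le\rho|S|$. Thus $\iota=\inf_S|\partial S|/|S|\ge d(1-\rho)$. By the bond version of \cite[Theorem~2]{BS96}, $p_c(\bG)\le1/(1+\iota)$. It follows that $\alpha_c\le(zd)^2\log(1+1/\iota)\le z^2d/(1-\rho)$. The bound on $M$ follows from $p_1=0$ and $p_n\le\rho^n$.
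\end{proof}

\section{Hardy inequalities}\label{sec:hardy}

From now on $\bG$ is nonamenable, except in the proof of Corollary~\ref{cor:all}. We set
\[
\gamma=\frac{1-\rho}{8d}.
\]
Throughout this section, $\kappa\in(\kappa_c,0]$, that is, $\rho<z\le1$.

\subsection{Averaging over the pole}
For $w\in\ell^2(V)$, let $\cE(w)=\langle w,(I-Q)w\rangle$. We call a function $\varphi:V\to(0,\infty)$ \emph{superharmonic} if $Q\varphi\le\varphi$. Each $G_y$ is superharmonic. Every superharmonic function satisfies
\begin{equation}\label{eq:harnack}
\varphi(x')\le zd\,\varphi(x)\qquad\text{for }x'\sim x.
\end{equation}
For superharmonic $\varphi$ and $\psi$, define
\[
W_{\varphi,\psi}(x)=\frac1{2zd}\sum_{x'\sim x}\bigg(\sqrt{\frac{\varphi(x')}{\varphi(x)}}-\sqrt{\frac{\psi(x')}{\psi(x)}}\,\bigg)^2 .
\]

\begin{lemma}\label{l:hardy}
For all superharmonic $\varphi,\psi$ and all $w\in\ell^2(V)$,
\[
\sum_xW_{\varphi,\psi}(x)\,w(x)^2\le\cE(w).
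\]
\end{lemma}

\begin{proof}
Let $\eta=\sqrt{\varphi\psi}$. The identity $\sqrt{ab}=\frac12(a+b)-\frac12(\sqrt a-\sqrt b)^2$ gives
\[
\frac{Q\eta}{\eta}=\frac12\Big(\frac{Q\varphi}{\varphi}+\frac{Q\psi}{\psi}\Big)-W_{\varphi,\psi}\le1-W_{\varphi,\psi}.
\]
Since $2w(x)w(x')\le w(x)^2\eta(x')/\eta(x)+w(x')^2\eta(x)/\eta(x')$ and $Q$ is symmetric, we have $\langle w,Qw\rangle\le\sum_xw(x)^2\,Q\eta(x)/\eta(x)$. The claim follows.
\end{proof}

\begin{lemma}\label{l:average}
For every superharmonic $\psi$ and every $x\in V$,
\[
\sum_yG(x,y)^2\,W_{G_y,\psi}(x)\ge\gamma B .
\]
\end{lemma}

\begin{proof}
Fix $x'\sim x$. Put $a_y=G(x',y)/G(x,y)$ and $b=\psi(x')/\psi(x)$. By \eqref{eq:harnack}, $a_y,b\le zd$, so $(\sqrt{a_y}-\sqrt b)^2\ge(a_y-b)^2/(4zd)$. Let $r_{x'}=\langle G_x,G_{x'}\rangle/B$. Since $\|G_x\|^2=\|G_{x'}\|^2=B$, we have $r_{x'}\in[0,1]$ and
\[
\sum_yG(x,y)^2(a_y-b)^2=\|G_{x'}-bG_x\|^2=B(1-2br_{x'}+b^2)\ge B(1-r_{x'}^2)\ge B(1-r_{x'}).
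\]
The operators $P$ and $G$ commute, so $\frac1d\sum_{x'\sim x}G_{x'}=PG_x$. Therefore
\[
\frac1d\sum_{x'\sim x}r_{x'}=\frac{\langle G_x,PG_x\rangle}{\|G_x\|^2}\le\rho .
\]
Altogether, the sum in the lemma is at least $\frac1{2z}\cdot\frac1{4zd}\cdot(1-\rho)B\ge\gamma B$.
\end{proof}

\subsection{Volume of the loops that meet a set}

\begin{proposition}\label{p:capacity}
For every finite $S\subset V$,
\begin{equation}\label{eq:cap}
\sum_{y\in V}\big(g-G^S(y,y)\big)\ge\gamma B|S| .
\end{equation}
Consequently,
\begin{equation}\label{eq:gbound}
g(\kappa)\le g(\kappa_c)\le1/\gamma
\end{equation}
and
\begin{equation}\label{eq:volume}
\sum_{y\notin S}\mu_\kappa(\ell:y\in\ell,\ \ell\cap S\ne\emptyset)\ge(\gamma^2M-1)|S| .
\end{equation}
\end{proposition}

\begin{proof}
Fix $y$ and let $w=G_y-G^S(y,\cdot)$. Then $w=G_y$ on $S$. By \eqref{eq:entrance}, $w\in\ell^2(V)$, and $(I-Q)w$ equals $H_S(y,\cdot)$ on $S$ and vanishes elsewhere. Hence
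\[
\cE(w)=\sum_{x\in S}H_S(y,x)G(x,y)=g-G^S(y,y).
\]
Apply Lemma~\ref{l:hardy} with $\varphi=G_y$ and $\psi=G_0$, keeping only the terms with $x\in S$:
\[
g-G^S(y,y)\ge\sum_{x\in S}G(x,y)^2\,W_{G_y,G_0}(x).
\]
Summing over $y$ and using Lemma~\ref{l:average} at each $x\in S$ proves \eqref{eq:cap}.

For $S=\{0\}$, the left-hand side of \eqref{eq:cap} is $\sum_yG(0,y)^2/g=B/g$. So $g\le1/\gamma$, and \eqref{eq:gbound} follows by monotone convergence as $\kappa\downarrow\kappa_c$.

Finally, by \eqref{eq:logG}, the summand in \eqref{eq:volume} equals $\log(g/G^S(y,y))$, which is at least $(g-G^S(y,y))/g$. Each $y\in S$ contributes $g$ to \eqref{eq:cap}. So the sum in \eqref{eq:volume} is at least $(\gamma B/g-1)|S|\ge(\gamma^2M-1)|S|$.
\end{proof}

The finiteness of $g(\kappa_c)$ is classical, see \cite[Theorem~7.8]{Woe00}.

\subsection{The triangle diagram}

\begin{proposition}\label{p:triangle}
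We have $T\ge\gamma^3B^3$.
\end{proposition}

\begin{proof}
Fix $x,y\in V$, and let
\[
w=\min\big\{G(x,y)\,G_0,\ G(0,y)\,G_x\big\}\in\ell^2(V).
\]
As a minimum of superharmonic functions, $w$ satisfies $(I-Q)w\ge0$. Bounding $w$ first by one term of the minimum and then by the other, we get
\[
\cE(w)\le G(x,y)\,\langle G_0,(I-Q)w\rangle=G(x,y)\,w(0)\le G(0,x)G(x,y)G(y,0).
\]
By \eqref{eq:supermult}, $G_xG_y\le g\,G(x,y)$ and $G_0G_y\le g\,G(0,y)$ pointwise, so $G_0G_xG_y\le g\,w$. Lemma~\ref{l:hardy} now yields
\[
\sum_vW_{G_x,G_0}(v)\,G(0,v)^2G(x,v)^2G(y,v)^2\le g^2\,G(0,x)G(x,y)G(y,0).
\]
Sum this over $x$ and $y$. The right-hand side becomes $g^2T$. On the left, for fixed $v$, the sum over $y$ gives $B$, and the sum over $x$ gives at least $\gamma B$ by Lemma~\ref{l:average}. The remaining sum over $v$ gives $B$. Thus $\gamma B^3\le g^2T$, and we conclude by \eqref{eq:gbound}.
\end{proof}

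\section{Exploration of clusters}\label{sec:explore}

Let $K=16\gamma^{-5}$. We write $S\leftrightarrow\infty$ if some vertex of $S$ has an infinite cluster.

\begin{proposition}\label{p:explore}
Let $\kappa\in(\kappa_c,0]$ and $\alpha\in(0,1]$ satisfy $\alpha M(\kappa)\ge K$, and put $\eps=\kappa-\kappa_c$. For every finite non-empty $S\subset V$,
\[
\P_{\alpha,\kappa}(S\leftrightarrow\infty)\ge\frac{\gamma}{64}\min\{1,\eps|S|\}.
\]
\end{proposition}

\begin{proof}
Note that $M\ge K\ge g$, so $B\le2M$. By \eqref{def:BT} and $\|G\|\le1/\eps$,
\begin{equation}\label{eq:M2}
M_2:=\sum_nn^2u_n\le2T\le\frac{2B}{\eps}\le\frac{4M}\eps .
\end{equation}
Let $R=4/\gamma^2$ and $n_0=16/(\gamma\eps)$. We first show that
\begin{equation}\label{eq:seed}
\P_{\alpha,\kappa}(S\leftrightarrow\infty)\ge\tfrac12\qquad\text{if }|S|\ge n_0 .
\end{equation}

Put $S_{-1}=\emptyset$ and $S_0=S$. Let $S_{k+1}$ be the union of $S_k$ and all open loops that meet $S_k$. These sets are almost surely finite. Condition on given values of $S_0,\dots,S_k$ with $|S_k|\ge R|S_{k-1}|$. The conditioning involves only loops that meet $S_{k-1}$, and the open ones among them lie in $S_k$. Hence
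\[
X=|S_{k+1}\setminus S_k|
\]
is the number of vertices outside $S_k$ that are covered by open loops from the class
\[
\mathcal A=\{\ell:\ell\cap S_k\ne\emptyset,\ \ell\cap S_{k-1}=\emptyset\},
\]
and the open loops in $\mathcal A$ still form a Poisson process with intensity $\alpha\mu_\kappa$.

For $y,y'\notin S_k$, let $m_{yy'}=\mu_\kappa(\ell\in\mathcal A:y,y'\in\ell)$ and $m_y=m_{yy}$. By \eqref{eq:volume} and \eqref{eq:length},
\[
\sum_{y\notin S_k}m_y\ge(\gamma^2M-1)|S_k|-M|S_{k-1}|\ge\tfrac12\gamma^2M|S_k|,
\]
where we used $\gamma^2M\ge4$ and $|S_{k-1}|\le\gamma^2|S_k|/4$. Moreover, $\alpha m_y\le\log g\le g-1$, so
\[
1-e^{-\alpha m_y}\ge\frac{\alpha m_y}{1+\alpha m_y}\ge\frac{\alpha m_y}{g}\ge\gamma\alpha m_y .
\]
Therefore
\[
\E X\ge\tfrac12\gamma^3\alpha M|S_k|\ge2R|S_k| .
\]

The indicators that $y$ and $y'$ are covered have covariance
\[
e^{-\alpha(m_y+m_{y'}-m_{yy'})}\big(1-e^{-\alpha m_{yy'}}\big)\le\alpha m_{yy'}.
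\]
So $\Var X\le\alpha\int_{\mathcal A}|\ell|^2\,d\mu_\kappa\le\alpha M_2|S_k|$ by \eqref{eq:length}. Chebyshev's inequality and \eqref{eq:M2} give
\[
\P\big(X<R|S_k|\big)\le\frac{4\Var X}{(\E X)^2}\le\frac{16M_2}{\gamma^6\alpha M^2|S_k|}\le\frac{M_2}{\gamma M|S_k|}\le\frac{n_0}{4|S_k|}.
\]
We sum over the first $k$ for which $|S_{k+1}|<R|S_k|$. The probability that such a $k$ exists is at most $\frac{n_0}{4|S|}\sum_{k\ge0}R^{-k}\le\frac12$. If there is none, then $S\leftrightarrow\infty$. This proves \eqref{eq:seed}.

For general $S$, take $N=\lceil n_0/|S|\rceil$ disjoint images of $S$ under automorphisms of $\bG$, and apply \eqref{eq:seed} to their union. By invariance and a union bound,
\[
\P_{\alpha,\kappa}(S\leftrightarrow\infty)\ge\frac1{2N}\ge\frac14\min\Big\{1,\frac{|S|}{n_0}\Big\}\ge\frac\gamma{64}\min\{1,\eps|S|\}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sqrt} and Corollary~\ref{cor:all}}\label{sec:proofs}

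\subsection{Proof of Theorem~\ref{thm:main}}
The first inequality in \eqref{eq:main} is Lemma~\ref{l:easy}(a). We prove the last one with $C=Kd/(1-\rho)$.

For $\kappa\ge0$, Lemma~\ref{l:easy}(c) gives $\alpha_cM\le d/(1-\rho)^3\le C$.

Let $\kappa\in(\kappa_c,0]$. If $M\ge K$, then Proposition~\ref{p:explore} applies with $\alpha=K/M$ and $S=\{0\}$, so $\alpha_c\le K/M$. If $M<K$, then Lemma~\ref{l:easy}(c) gives $\alpha_c\le d/(1-\rho)\le C/M$.

For $\kappa>\kappa_c$ we now have $\alpha_c(\kappa_c)\le\alpha_c(\kappa)\le C/M(\kappa)$. Since $M(\kappa)\uparrow M(\kappa_c)$ as $\kappa\downarrow\kappa_c$, the bound holds at $\kappa_c$. The case $\kappa<\kappa_c$ is Lemma~\ref{l:easy}(b).\qed

\subsection{Proof of Corollary~\ref{cor:all}}
If $\bG$ is nonamenable, then $M(0)<\infty$ and the claim is Theorem~\ref{thm:main}. If $\bG$ is amenable, then $\kappa_c=0$, and parts (a) and (b) of Lemma~\ref{l:easy} settle all $\kappa\ne0$.

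Let $\kappa=0$. On a transient transitive graph, the metric graph loop ensemble has critical intensity $1/2$ \cite{CDL24}. Its clusters contain the discrete ones \cite{Lup16}, so $\alpha_c(0)\ge1/2$. On a recurrent graph, $M(0)=\infty$. For $y\ne0$ and $\kappa>0$, \eqref{eq:logG} gives
\[
\mu_0(\ell:0,y\in\ell)\ge\mu_\kappa(\ell:0,y\in\ell)=\log\big(g(\kappa)/G^{\{0\}}(y,y)\big).
\]
As $\kappa\downarrow0$, the numerator diverges and the denominator stays bounded. So $\cC(0)=V$ almost surely for every $\alpha>0$.\qed

\subsection{Proof of Theorem~\ref{thm:sqrt}}
For $z\in(\rho,1]$, let $\beta(z)=B/z^2=\sum_n(n+1)p_nz^{-n-2}$. By \eqref{def:BT} and Proposition~\ref{p:triangle},
\[
-\beta'(z)=\frac{2T}{z^3}\ge2\gamma^3z^3\beta(z)^3 .
\]
Thus $(\beta^{-2})'\ge4\gamma^3\rho^3$. Integrating from $\rho$ to $z$, we obtain
\begin{equation}\label{eq:bubble}
M\le B\le\beta(z)\le\tfrac12(\gamma\rho)^{-3/2}(z-\rho)^{-1/2}.
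\end{equation}
Since $z-\rho=\kappa-\kappa_c$, this proves \eqref{eq:sqrt} for $\kappa\le0$. For $\kappa\ge0$, it follows from Lemma~\ref{l:easy}(c), because $z^2\ge\sqrt{z-\rho}$.

By the spectral theorem, $p_n$ is the $n$-th moment of a probability measure on $[-\rho,\rho]$. Hence $p_{2n+2}\le\rho^2p_{2n}$ and $p_{2n+1}\le\rho\,p_{2n}$. In particular $u_{2j}$ is non-increasing in $j$, and
\[
B\ge\sum_{j=0}^n(2j+1)u_{2j}\ge n^2p_{2n}z^{-2n}.
\]
Choose $z=\rho\big(1+(1-\rho)/n\big)\le1$. Then $z^{2n}\le e^2\rho^{2n}$, and \eqref{eq:bubble} gives $B\le C\sqrt n$. This proves \eqref{eq:return} at even times. The odd times follow from $p_1=0$ and $p_{2n+1}\le\rho\,p_{2n}$.\qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

For $\kappa<\kappa_c$ both thresholds vanish, and the same holds at $\kappa_c$ if $M(\kappa_c)=\infty$. By monotonicity, it therefore suffices to consider killing parameters larger than $\kappa_c$. In this section, constants may depend on all fixed parameters.

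\subsection{Pivotal loops}
For a finite set $S$, let $\cC_S$ be the cluster of $0$ formed by the open loops contained in $S$. Following \cite{DCT16}, define for $S\ni0$
\[
\Phi(S)=\alpha\sum_{\ell\not\subset S}\mu_\kappa(\ell)\,|\ell|\,\P_{\alpha,\kappa}(\ell\cap\cC_S\ne\emptyset).
\]

\begin{lemma}\label{l:Phi}
If $\chi(\alpha,\kappa)=\infty$, then $\Phi(S)\ge1$ for every finite $S\ni0$.
\end{lemma}

\begin{proof}
For $N\ge1$, let $\chi_N=\sup_{|\Lambda|\le N}\E|\cC_\Lambda|<\infty$. Fix $\Lambda$ with $|\Lambda|\le N$ and condition on $\cC_S=A$. This event depends only on the loops that lie in $S$ and meet $A$.

Let $y\in\cC_\Lambda\setminus A$. In a chain of open loops in $\Lambda$ from $0$ to $y$, consider the last loop $\ell$ that meets $A$. It is not contained in $S$, since otherwise it would be contained in $A$. Moreover, $y$ lies on $\ell$ or is joined to a vertex of $\ell$ by open loops in $\Lambda$ that avoid $A$.

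The loops in $S$ meeting $A$, the other loops meeting $A$, and the loops avoiding $A$ form three disjoint classes, and so they are independent. By transitivity, $\chi_N\le|S|+\Phi(S)\chi_N$. If $\Phi(S)<1$, then $\chi=\lim_N\chi_N<\infty$.
\end{proof}

Fix a finite set $\Lambda\ni0$ and $h\ge0$. Color each vertex green with probability $1-e^{-h}$, independently of everything else. Let $\cS$ be the set of vertices whose cluster lies in $\Lambda$ and contains no green vertex. Put
\[
q=\P(0\notin\cS),\qquad\pi(\ell)=\P\big(0\in\cS,\ \ell\cap\cC(0)\ne\emptyset,\ \ell\not\subset\cS\big).
\]
Thus $\pi(\ell)$ is the probability that adding $\ell$ removes $0$ from $\cS$. The event $\{\cS=S\}$ does not depend on the loops contained in $S$, and on this event $\cC(0)=\cC_S$ if $0\in S$. So if $\chi(\alpha,\kappa)=\infty$, Lemma~\ref{l:Phi} gives
\begin{equation}\label{eq:pivotal}
\alpha\sum_\ell\mu_\kappa(\ell)\,|\ell|\,\pi(\ell)=\sum_{S\ni0}\P(\cS=S)\,\Phi(S)\ge1-q .
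\end{equation}

A loop affects $\cS$ only through its intersection with $\Lambda$ and through whether it leaves $\Lambda$. Grouping loops accordingly, $q$ is a function of finitely many Bernoulli parameters, which are smooth in $\alpha$ and $\kappa>\kappa_c$. Russo's formula gives
\begin{equation}\label{eq:russo}
\partial_\alpha q=\sum_\ell\mu_\kappa(\ell)\pi(\ell),\qquad-z\,\partial_\kappa q=\alpha\sum_\ell\mu_\kappa(\ell)\len(\ell)\pi(\ell).
\end{equation}

\subsection{Proof of part (i)}
Let $\kappa_c<\kappa'<\kappa$ and $\alpha>\alpha_\#(\kappa)$, and take $h=0$. The susceptibility is infinite for all killing parameters in $[\kappa',\kappa]$. Since $|\ell|\le\len(\ell)$, \eqref{eq:pivotal} and \eqref{eq:russo} give $-z\,\partial_\kappa q\ge1-q$ on this interval. Integrating and letting $\Lambda\uparrow V$, we obtain
\[
\theta(\alpha,\kappa')\ge1-\frac{1+\kappa'}{1+\kappa}>0 .
\]
So $\alpha_c(\kappa')\le\alpha_\#(\kappa)$. In particular, $\alpha_c=\alpha_\#$ at every continuity point of the monotone function $\alpha_\#$.\qed

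\subsection{Proof of part (ii)}
Let $\kappa>\kappa_c$, and suppose that $\alpha_\#(\kappa)<\alpha_1<\alpha_2<\alpha_3<\alpha_c(\kappa)$. Let $m(h)$ be the probability under $\P_{\alpha_2,\kappa}$ that $\cC(0)$ contains a green vertex. We derive incompatible bounds on $m(h)$ as $h\downarrow0$.

\smallskip
\emph{Lower bound.} By \eqref{eq:length},
\[
\sum_{\len(\ell)>L}\mu_\kappa(\ell)\,|\ell|\,\pi(\ell)\le\E\big[|\cC(0)|;\,0\in\cS\big]\sum_{n>L}nu_n\le\frac1h\sum_{n>L}n(\rho/z)^n,
\]
where we used $se^{-hs}\le1/h$. For $L=\lceil C\log(1/h)\rceil$ with $C$ large and $h$ small, the right-hand side is at most $1/(4\alpha_2)$. Then \eqref{eq:pivotal} and \eqref{eq:russo} give $\alpha_2L\,\partial_\alpha q\ge\frac34-q$ on $[\alpha_1,\alpha_2]$. So at $\alpha_2$ we have $q\ge\min\{\frac12,(\alpha_2-\alpha_1)/(4\alpha_2L)\}$. Letting $\Lambda\uparrow V$ yields
\begin{equation}\label{eq:mlower}
m(h)\ge c/\log(1/h).
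\end{equation}

\smallskip
\emph{Upper bound.} We follow the scheme of \cite{Hut20}, with a count of cluster mergers in place of the two-ghost inequality. Give the edges independent uniform labels $U_e\in[0,1]$. Let $\omega_t$ consist of the edges traversed by $\cL_{\alpha_2,\kappa}$ and the edges with $U_e\le t$. Put $t_0=1-\exp(-(\alpha_3-\alpha_2)/(zd)^2)$. Using loops of length two, $\omega_{t_0}$ is dominated by the set of edges traversed by $\cL_{\alpha_3,\kappa}$, so its components are finite.

Let $t\le t_0$ and let $\cC_t$ be the component of $0$ in $\omega_t$. By the mass transport principle \cite[Chapter~8]{LP16}, every non-negative equivariant function $F$ of the configuration and a vertex satisfies
\begin{equation}\label{eq:mtp}
\E F(0)=\E\Big[\frac1{|\cC_t|}\sum_{x\in\cC_t}F(x)\Big].
\end{equation}

Call a component green if it contains a green vertex. Let $D_t(x,y)$ be the event that $x$ and $y$ lie in distinct green components of $\omega_t$. Call an edge $e$ a \emph{merger} if $U_e\le t_0$ and its endpoints lie in distinct green components just before time $U_e$. Each merger reduces the number of green components by one. So a component of $\omega_{t_0}$ has at most as many mergers as green vertices. By \eqref{eq:mtp},
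\[
\sum_{x\sim0}\int_0^{t_0}\P\big(D_t(0,x)\big)\,dt\le\E[\text{number of mergers incident to }0]\le2(1-e^{-h})\le2h .
\]
Hence we can fix $t\in[t_0/2,t_0]$ such that $\P(D_t(x,x'))\le4h/t_0$ for all $x\sim x'$.

Let $0=x_0,\dots,x_k=y$ be a geodesic with $k\le r$. On $D_t(0,y)$, let $j$ be the first index for which $x_j$ lies in a green component other than $\cC_t$. Adding the first $j-1$ edges of the geodesic to $\omega_t$ produces the event $D_t(x_{j-1},x_j)$, and this modification costs a factor at most $t^{-(j-1)}$ in probability. Summing over $j$,
\[
\P\big(D_t(0,y)\big)\le r\,(2/t_0)^r\cdot4h/t_0 .
\]
By the Harris inequality, the components of $0$ and $y$ are both green with probability at least $m(h)^2$. So $m(h)^2\le\P(y\in\cC_t)+\P(D_t(0,y))$. We average over $y$ with weights $P^r(0,y)$. By \eqref{eq:mtp},
\[
\sum_yP^r(0,y)\,\P(y\in\cC_t)=\E\Big[\frac{\langle\mathbf 1_{\cC_t},P^r\mathbf 1_{\cC_t}\rangle}{|\cC_t|}\Big]\le\rho^r,
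\]
which is Schramm's lemma. Therefore $m(h)^2\le\rho^r+4r(2/t_0)^rh/t_0$ for all $r\ge1$. Taking $r=\lceil c\log(1/h)\rceil$ with $c$ small gives $m(h)\le Ch^\delta$ for some $\delta>0$. This contradicts \eqref{eq:mlower}.\qed

\section{Percolation probability at the critical killing}\label{sec:theta}

In this section, we prove Theorem~\ref{thm:theta}. Here $u_n=p_n\rho^{-n}$, and $\nu$ is taken at $\kappa=\kappa_c$.

\subsection{Upper bounds}
Let $\kappa=\kappa_c+\eps_{2\alpha}$. Then $\alpha M(\kappa)=1/2$, so $\chi(\alpha,\kappa)\le2$ by Lemma~\ref{l:easy}(a). The ensemble $\cL_{\alpha,\kappa_c}$ is the sum of $\cL_{\alpha,\kappa}$ and an independent Poisson process with intensity $\alpha(\mu_{\kappa_c}-\mu_\kappa)$. For $\cC(0)$ to be infinite, a loop of the second process must meet the finite cluster of $0$ in the first. Thus
\[
\theta(\alpha,\kappa_c)\le2\alpha\,(\mu_{\kappa_c}-\mu_\kappa)(\ell:0\in\ell)\le2\alpha\big(g(\kappa_c)-g(\kappa)\big)=\Theta(2\alpha).
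\]
Since $g'(\kappa)=-M(\kappa)/z$, \eqref{eq:sqrt} gives $g(\kappa_c)-g(\kappa_c+\eps)\le C\sqrt\eps$. It also gives $\sqrt{\eps_\alpha}\le C\alpha$. Hence $\Theta(\alpha)\le C\alpha^2$ for all $\alpha>0$.

\subsection{Lower bound}
We first compare the volume of a loop with its length.

\begin{lemma}\label{l:range}
For every $\eps>0$,
\[
\int_{\ell\ni0}\min\{1,\eps|\ell|\}\,d\mu_{\kappa_c}\ge\frac{\gamma^2\rho}4\big(g(\kappa_c)-g(\kappa_c+\eps)\big).
\]
\end{lemma}

\begin{proof}
Let $f(n)=\min\{1,\eps n\}$ and $I=\int f(\len)\,d\nu=\sum_nu_nf(n)$. By \eqref{eq:gbound}, $I<\infty$. Put $D=\frac1{\len}\sum_xN_x^2\ge1$. By the Cauchy--Schwarz inequality, $|\ell|\ge\len/D$. So the integral in the lemma is at least
\[
I'=\int\frac{f(\len)}{N_0D}\,d\nu .
\]
Let $1\le s\le t\le n$. By transitivity, the based loops of length $n$ with $v_s=v_t$ have $\nu$-mass $u_{t-s}u_{n-(t-s)}$. Counting such pairs, we get
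\[
\int_{\len=n}N_0\,d\nu\le\sum_{j=0}^nu_ju_{n-j},\qquad
\int_{\len=n}D\,d\nu=u_n+\sum_{j=1}^{n-1}\frac{2(n-j)}nu_ju_{n-j}\le\sum_{j=0}^nu_ju_{n-j},
\]
where the last step uses the symmetry $j\leftrightarrow n-j$. Since $f(n)\le f(j)+f(n-j)$, both $\int f(\len)N_0\,d\nu$ and $\int f(\len)D\,d\nu$ are at most $2g(\kappa_c)I\le2I/\gamma$. H\"older's inequality gives $I^3\le I'(2I/\gamma)^2$, that is, $I'\ge\gamma^2I/4$. Finally,
\[
g(\kappa_c)-g(\kappa_c+\eps)=\sum_nu_n\big(1-(1+\eps/\rho)^{-n}\big)\le I/\rho.\qedhere
\]
\end{proof}

Let $\alpha\in(0,1]$, $\eps=\eps_{\alpha/(2K)}$ and $\kappa=\kappa_c+\eps$. Then $\frac\alpha2M(\kappa)=K$. By Lemma~\ref{l:easy}(c), $M(\kappa)\ge K>M(0)$, so $\kappa<0$.

The ensemble $\cL_{\alpha,\kappa_c}$ contains independent copies of $\cL_{\alpha/2,\kappa_c}$ and $\cL_{\alpha/2,\kappa}$. By \eqref{eq:length} and \eqref{eq:gbound}, the loops through $0$ have $\mu_{\kappa_c}$-mass at most $1/\gamma$. So a given loop $\ell\ni0$ is the only loop through $0$ in the first copy with probability at least $e^{-1/\gamma}\frac\alpha2\mu_{\kappa_c}(\ell)$. On this event, we apply Proposition~\ref{p:explore} to the second copy with $S=\ell$. Together with Lemma~\ref{l:range}, this gives
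\[
\theta(\alpha,\kappa_c)\ge c\alpha\int_{\ell\ni0}\min\{1,\eps|\ell|\}\,d\mu_{\kappa_c}\ge c\,\Theta\Big(\frac\alpha{2K}\Big),
\]
and the proof of Theorem~\ref{thm:theta} is complete.\qed

\begin{thebibliography}{BDKM26}

\bibitem[BS96]{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1 (1996), 71--82.

\bibitem[BDKM26]{BDKM26} V.~Betz, A.~Drewitz, A.~Klippel and C.~M\"onch. (Non-)coincidence of critical parameters for Poisson zoos and loop soup percolation on $\Z^d$, $d>4$, and $\T_d$, $d\ge3$. arXiv:2608.11198.

\bibitem[CaS87]{CaS87} D.~I.~Cartwright and P.~M.~Soardi. A local limit theorem for random walks on the Cartesian product of discrete groups. \emph{Boll. Un. Mat. Ital. A} (7) 1 (1987), 107--115.

\bibitem[CDL24]{CDL24} Y.~Chang, H.~Du and X.~Li. Percolation threshold for metric graph loop soup. \emph{Bernoulli} 30 (2024). arXiv:2304.08225.

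\bibitem[CS16]{CS16} Y.~Chang and A.~Sapozhnikov. Phase transition in loop percolation. \emph{Probab. Theory Related Fields} 164 (2016), 979--1025.

\bibitem[DFP14]{DFP14} B.~Devyver, M.~Fraas and Y.~Pinchover. Optimal Hardy weight for second-order elliptic operator: an answer to a problem of Agmon. \emph{J. Funct. Anal.} 266 (2014), 4422--4489.

\bibitem[DCT16]{DCT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016), 725--745.

\bibitem[Gou14]{Gou14} S.~Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.} 27 (2014), 893--928.

\bibitem[Hut20]{Hut20} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48 (2020), 1352--1371.

\bibitem[KPP18]{KPP18} M.~Keller, Y.~Pinchover and F.~Pogorzelski. Optimal Hardy inequalities for Schr\"odinger operators on graphs. \emph{Comm. Math. Phys.} 358 (2018), 767--790.

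\bibitem[Koz11]{Koz11} G.~Kozma. Percolation on a product of two trees. \emph{Ann. Probab.} 39 (2011), 1864--1895.

\bibitem[LJ11]{LJ11} Y.~Le Jan. \emph{Markov paths, loops and fields}. Lecture Notes in Math. 2026, Springer, 2011.

\bibitem[LJL13]{LJL13} Y.~Le Jan and S.~Lemaire. Markovian loop clusters on graphs. \emph{Illinois J. Math.} 57 (2013), 525--558.

\bibitem[Lup16]{Lup16} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44 (2016), 2117--2146.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.

\bibitem[MS26]{MS26} L.~Makowiec and A.~Sapozhnikov. Critical curve of loop percolation on the $d$-regular tree. arXiv:2606.27520.

\bibitem[M\"on26]{Mon26} C.~M\"onch. Loop soup percolation and boundary dimension on metric trees. arXiv:2610.12053.

\bibitem[PR25]{PR25} G.~Pete and S.~Rokob. Nonamenable Poisson zoo. arXiv:2505.07145.

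\bibitem[Tan22]{Tan22} P.~Tang. Return probabilities on nonunimodular transitive graphs. \emph{Electron. J. Probab.} 27 (2022). arXiv:2106.03174.

\bibitem[Woe00]{Woe00} W.~Woess. \emph{Random walks on infinite graphs and groups}. Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
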